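\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[headings]{fullpage}
\usepackage{hyperref}

\newtheorem{introtheorem}{Theorem}
\renewcommand{\theintrotheorem}{\Alph{introtheorem}}
\newtheorem{introcorollary}[introtheorem]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\g}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fd}{\mathfrak d}
\newcommand{\cT}{\mathcal T}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
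\newcommand{\cF}{\mathcal F}
\newcommand{\cX}{\mathcal X}
\newcommand{\cO}{\mathcal O}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\dlog}{dlog}

\begin{document}
\title{Automorphisms and deformations of spherical Schubert varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the automorphism group and the semiuniversal deformation of every spherical Schubert variety in the affine Grassmannian of a complex simple group, and we solve the isomorphism problem for these varieties. Outside type $C$, all vector fields come from the current algebra and the Segal-Sugawara operators. In every type, the Beilinson-Drinfeld family is versal. It follows that a spherical Schubert variety is rigid exactly when its coweight is fundamental, and smoothable exactly when its coweight is a sum of minuscule coweights. The proofs use the highest-root component of a vector field and the commutation relations of the Segal-Sugawara operators.
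\end{abstract}
\maketitle

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Fix a complex simple algebraic group $G$ of adjoint type and a maximal torus $T$. Put $O=\C[[t]]$ and $K=\C((t))$, so that the affine Grassmannian is $\Gr_G=G(K)/G(O)$. A nonzero dominant coweight $\lambda$ determines a $T$-fixed point $e_\lambda$ and a $G(O)$-orbit $\Gr_\lambda$. The closure $\Gr_{\preceq\lambda}$ of this orbit is a spherical Schubert variety.

The \emph{isomorphism problem} asks when two Schubert varieties are isomorphic as abstract varieties. It was studied in type $A$ by Develin, Martin and Reiner \cite{DMR}, and solved by Richmond and Slofstra \cite{RS} inside the full flag varieties of Kac-Moody groups. For partial flag varieties it is open; Richmond, Tarigradschi and Xu \cite{RTX} settled the cominuscule case. A related problem is to extend to Schubert varieties the theorems of Bott \cite{Bo} and Demazure \cite{De}, which say that a flag variety is rigid and give its automorphism group. Partial results in finite type are due to Kannan \cite{Ka}; see also \cite{CKP}. For spherical Schubert varieties, as far as we know, answers have been available only in small cases. These include minuscule $\lambda$, which gives a flag variety, and quasi-minuscule $\lambda$, which gives a cone over one.

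Our starting point is the work of Besson, Hong and Yu \cite{BHY1,BHY2} on Finkelberg-Mirkovi\'c schemes. Let $\theta$ be the highest root and put
\[
m=\la\lambda,\theta\ra .
\]
For simply-laced $G$, they show that the Segal-Sugawara operator $L_k$ kills the level one Demazure module attached to $\lambda$ once $k\geq\max(m-1,1)$ \cite[Theorem~2.4]{BHY2}. They then commute $L_k$ with a current to exclude certain tangent vectors in the highest-root direction. Automorphisms and deformations are not considered there.

In this paper, we apply their idea to sections of the tangent and normal sheaves instead of single tangent vectors. This solves both problems for all spherical Schubert varieties.

To state the results, write $\lambda=\sum_i\lambda_i\omega_i^\vee$ in terms of fundamental coweights, with Bourbaki numbering. Put $O_m=O/t^mO$, and let $\Out_\lambda$ be the group of Dynkin diagram automorphisms which fix $\lambda$. By ``type $C$'' we mean $C_n$ with $n\geq2$, including $B_2$.

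\begin{introtheorem}[Theorem \ref{thm:aut}]\label{intro:aut}
If $G$ is not of type $C$, then
\[
\Aut(\Gr_{\preceq\lambda})=G(O_m)\rtimes\bigl(\Aut(O_m)\times\Out_\lambda\bigr).
\]
If $G$ is of type $C$, then $\Aut(\Gr_{\preceq\lambda})$ is connected. As a $G$-module, its Lie algebra is the sum of the Lie algebra of $G(O_m)\rtimes\Aut(O_m)$ and $\lambda_1$ copies of the second fundamental representation.
\end{introtheorem}

The Lie algebra of $\Aut(O_m)$ is spanned by the vector fields of $L_0,\dots,L_{m-2}$. Thus the Segal-Sugawara operators which survive the bound of \cite{BHY2} account for all the vector fields, outside type $C$, that do not come from the current algebra. We also deduce a description of the automorphisms of the affine Grassmannian itself (Corollary~\ref{cor:Gr}).

The isomorphism problem has the following answer, with no exceptional cases.

\begin{introtheorem}[Theorem \ref{thm:iso}]\label{intro:iso}
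Let $G,G'$ be adjoint simple groups, with nonzero dominant coweights $\lambda,\lambda'$. Then $\Gr_{\preceq\lambda}\simeq\Gr_{\preceq\lambda'}$ if and only if some isomorphism of Dynkin diagrams carries $\lambda$ to $\lambda'$.
\end{introtheorem}

We now turn to deformations. Let $\A^\lambda$ be the space of tuples $p=(p_i)$ of monic polynomials with $\deg p_i=\lambda_i$. The Beilinson-Drinfeld family \cite{BD,Zh1} is a flat family $\cX\to\A^\lambda$ with fibers
\begin{equation}\label{eq:fiber}
\cX_p=\prod_{z\in\C}\Gr_{\preceq\nu_z(p)},\qquad \nu_z(p)=\sum_i\operatorname{ord}_z(p_i)\,\omega_i^\vee .
\end{equation}
Its fiber at $o=(t^{\lambda_i})$ is $\Gr_{\preceq\lambda}$. Such families were used in \cite{KWWY} to deform transversal slices. Let $\A^\lambda_0$ be the hyperplane on which the roots of $\prod_ip_i$ add up to zero.

\begin{introtheorem}[Theorem \ref{thm:def}]\label{intro:def}
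The restriction of $\cX$ to $\A_0^\lambda$ is a semiuniversal deformation of $\Gr_{\preceq\lambda}$ at $o$. In particular, the deformations of $\Gr_{\preceq\lambda}$ are unobstructed, and the first-order deformations form a space of dimension $\sum_i\lambda_i-1$.
\end{introtheorem}

So the abstract variety $\Gr_{\preceq\lambda}$ can be deformed only by moving points apart on the curve.

\begin{introcorollary}[Corollary \ref{cor:smooth}]\label{intro:smooth}
The variety $\Gr_{\preceq\lambda}$ is infinitesimally rigid if and only if $\lambda$ is a fundamental coweight. It is smoothable if and only if $\lambda$ is a sum of minuscule coweights.
\end{introcorollary}

All our results concern $G(O)$-stable Schubert varieties over $\C$. We do not settle the isomorphism problem for other Schubert varieties in partial flag varieties.

Here is an outline of the proofs. A section of the tangent sheaf of $\Gr_G$ along $\Gr_\lambda$ is determined by its component in the highest-root direction, much as a contact vector field is determined by its Hamiltonian. The possible components are controlled by the local Weyl module of highest weight $\theta$. Outside type $C$, this module is $\g\oplus\C$. The summand $\g$ gives the currents, and the summand $\C$ gives one candidate for each $L_k$, $k\in\Z$. Commuting a candidate with $h\otimes t$, for $h$ in the Cartan subalgebra, rules out $k\leq-2$. The remaining operators behave as follows:
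\[
\begin{array}{c|l}
k\geq m-1 & L_k \text{ vanishes on }\Gr_{\preceq\lambda},\\
0\leq k\leq m-2 & L_k \text{ is a nonzero vector field on }\Gr_{\preceq\lambda},\\
k=-1 & L_k \text{ moves }\Gr_{\preceq\lambda}\text{ inside }\Gr_G .
\end{array}
\]
The same test computes the sections of the normal sheaf. A vanishing theorem shows that every first-order deformation of $\Gr_{\preceq\lambda}$ maps to $\Gr_G$, and Theorem~\ref{intro:def} follows. The operator $L_{-1}$ is responsible for the term $-1$ in its dimension formula.

\section{Sugawara operators and vector fields}\label{sec:sug}

In this section, we construct sections of the tangent sheaf of $\Gr_G$ along a Schubert variety. We then list all functions which could be the highest-root component of such a section.

\subsection{Spherical Schubert varieties}\label{subsec:not}

Let $\g$ and $\fh$ be the Lie algebras of $G$ and $T$, let $\Phi$ be the root system, and let $B^\pm=TN^\pm$ be opposite Borel subgroups. We choose root vectors $x_\alpha$, and write $V(\eta)$ for the irreducible module of highest weight $\eta$. If $G$ is not simply-laced, then $\theta_s$ is the highest short root and $m_s=\la\lambda,\theta_s\ra$, so that $1\leq m_s\leq m$. Statements about $\theta_s$ are to be ignored in the simply-laced case. For a $G$-module $V$, we put $V(O)=V\otimes O$ and $V(K)=V\otimes K$, and write $gv$ for the action of $g\in G(K)$ on $v\in V(K)$.

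Put $X=\Gr_{\preceq\lambda}$, and let $e$ be the base point of $\Gr_G$. We use the following standard facts.
\begin{enumerate}
\item The variety $X$ is normal, $\operatorname{Pic}X=\Z$, and $H^q(X,\cO_X)=0$ for $q>0$. A Bott-Samelson resolution $f\colon Z\to X$ satisfies $Rf_*\cO_Z=\cO_X$. See \cite{Ku,Zh2}.
\item The smooth locus of $X$ is $\Gr_\lambda$ \cite{EM,MOV}. Its complement has codimension at least two.
\item The ind-scheme $\Gr_G$ is formally smooth \cite{BD}.
\end{enumerate}
Let $\cT$ be the restriction to $X$ of the tangent sheaf of $\Gr_G$. It is a union of vector bundles, and its fiber at $ge$ is $\g(K)/g\,\g(O)$. On $\Gr_\lambda$, we define the normal sheaf $\cN$ by the exact sequence
\begin{equation}\label{eq:normal}
0\to T_{\Gr_\lambda}\to\cT|_{\Gr_\lambda}\to\cN\to0 .
\end{equation}

\subsection{Sugawara vector fields}

For $g\in G(K)$, put $\dlog g=g'g^{-1}\in\g(K)$, where the prime denotes $d/dt$. Then
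\begin{equation}\label{eq:dlog}
\dlog(gh)=\dlog g+g\dlog h,\qquad \dlog t^\lambda=\lambda t^{-1},\qquad \dlog G(O)\subset\g(O).
\end{equation}
The Segal-Sugawara operators satisfy $[L_k,xt^j]=-j\,xt^{k+j}$, so $L_k$ acts on $\g(K)$ as the derivation $-t^{k+1}d/dt$. For $k\geq-1$ this derivation preserves $O$. Up to sign, the resulting vector field on $\Gr_G$ has the value $t^{k+1}\dlog g$ at $ge$.

Type $C$ requires a slightly larger family. If $\g=\mathfrak{sp}_{2n}$ with $n\geq2$, let $\fs\simeq V(\theta_s)$ be the space of traceless endomorphisms of $\C^{2n}$ which are self-adjoint for the symplectic form. In all other types, put $\fs=0$. Let $\fa=\C\oplus\fs$, and define a $G$-equivariant product $\fa\otimes\g\to\g$ by
\[
1\circ x=x,\qquad A\circ x=\tfrac12(Ax+xA)\quad(A\in\fs).
\]
We extend it $K$-bilinearly, and set
\[
\fa_\lambda=O\oplus t^{m_s}\fs(O)\subset\fa(O).
\]

\begin{lemma}\label{lem:fields}
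For $x\in\g(K)$ and $A\in\fa_\lambda$, the formulas
\[
\xi_x(ge)=x,\qquad \xi_A(ge)=A\circ\dlog g\qquad \bigl(\mathrm{mod}\ g\,\g(O)\bigr)
\]
define sections of $\cT$ over $X$.
\end{lemma}

\begin{proof}
Only $\xi_A$ needs an argument. Every weight $\gamma$ of $\fs$ satisfies $|\la\lambda,\gamma\ra|\leq m_s$. Hence $g^{-1}A\in\fa(O)$ whenever $ge\in\Gr_\lambda$. This is a closed condition and $X$ is reduced, so it holds on $X$. By \eqref{eq:dlog}, replacing $g$ by $gh$ with $h\in G(O)$ adds $g\bigl((g^{-1}A)\circ\dlog h\bigr)$ to $A\circ\dlog g$. This term lies in $g\,\g(O)$.
\end{proof}

Thus $\xi_{t^{k+1}}$ is the vector field of $L_k$, up to sign.

\subsection{Highest-root components}

We call a map from $G(O)$ to a vector space \emph{regular} if it is given by a morphism from some $G(O/t^NO)$ to a finite-dimensional subspace. The group $G(O)$ acts on regular maps by $(g\cdot f)(g_1)=f(g^{-1}g_1)$. The loop rotation group $\Gm$ also acts on all the spaces below, and each of them is a union of finite-dimensional representations of $G(O)\rtimes\Gm$.

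For $\eta\in\Phi\cup\{0\}$, let $\cF_\eta$ be the space of regular functions $f\colon G(O)\to\C$ such that
\[
f(gb)=\eta(b(0))^{-1}f(g)\qquad(b\in B^-(O)).
\]
Such spaces are known to be dual to local Weyl modules; see \cite{CP,BF}. We need only the following bounds, which are proved in Appendix~\ref{app}.

\begin{lemma}\label{lem:weyl}
We have $\cF_\eta=0$ unless $\eta\in\{\theta,\theta_s,0\}$. Moreover, $\cF_0=\C$, the $G$-module $\cF_{\theta_s}$ embeds in $V(\theta_s)$, and $\dim\cF_\theta\leq\dim\g+\dim\fa$.
\end{lemma}

Let $\pi\colon\g(K)\to K$ be the coefficient of $x_\theta$. It satisfies $\pi(bx)=\theta(b)\pi(x)$ for $b\in B^-(O)$, where $\theta(b)\in O^\times$. For $c\in\Z$, let $\mathcal W_c$ be the space of regular maps $F\colon G(O)\to K/t^cO$ such that $F(gb)=\theta(b)^{-1}F(g)$ for $b\in B^-(O)$. For $x\in\g(K)$ and $A\in\fa(K)$, define
\[
F_x(g)=\pi(g^{-1}x),\qquad F_A(g)=\pi\bigl(g^{-1}(A\circ\dlog g)\bigr).
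\]
All weights of $\fa$ are strictly smaller than $\theta$, so
\begin{equation}\label{eq:low}
\pi(A\circ y)=0\qquad\text{for }A\in\fa(K),\ y\in(\operatorname{Lie}B^-)(K).
\end{equation}
By \eqref{eq:dlog} and \eqref{eq:low}, both $F_x$ and $F_A$ define elements of $\mathcal W_c$.

\begin{proposition}\label{prop:W}
The map $(x,A)\mapsto F_x+F_A$ is an isomorphism
\[
\g(K)/t^c\g(O)\ \oplus\ \fa(K)/t^c\fa(O)\ \xrightarrow{\ \sim\ }\ \mathcal W_c .
\]
For $y\in\g(O)$, we have
\begin{equation}\label{eq:comm}
y\cdot F_x=F_{[y,x]},\qquad y\cdot F_A=F_{y\cdot A}-F_{A\circ y'} .
\end{equation}
\end{proposition}

\begin{proof}
For $x\in\g$ and $A\in\fa$, the map $F_x+F_A$ takes values in $O$, and its constant term lies in $\cF_\theta$. Suppose that this constant term is zero. Evaluating on $G$ gives $x=0$. Evaluating at $\exp(ty)g_0$, with $y\in\g$ and $g_0\in G$, gives $\pi(g_0^{-1}(A\circ y))=0$. Hence $A\circ y=0$ for all $y$. The summands $\C$ and $\fs$ are non-isomorphic and irreducible, and neither acts by zero, so $A=0$. By Lemma~\ref{lem:weyl}, we obtain an isomorphism $\g\oplus\fa\simeq\cF_\theta$.

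If $F\in\mathcal W_c$ takes values in $t^kO/t^cO$ with $k<c$, then its $t^k$-coefficient lies in $\cF_\theta$. So there is a unique pair $(x,A)\in\g\oplus\fa$ for which $F-F_{t^kx}-F_{t^kA}$ takes values in $t^{k+1}O/t^cO$. The first assertion follows by induction on $c-k$.

For \eqref{eq:comm}, substitute $\exp(-\epsilon y)g$ for $g$ with $\epsilon^2=0$, and use
\[
\dlog(\exp(-\epsilon y)g)=-\epsilon y'+\exp(-\epsilon y)\dlog g. \qedhere
\]
\end{proof}

For $A=t^{k+1}$, the second formula in \eqref{eq:comm} is the commutation relation between $L_k$ and the currents. Under loop rotation, $F_{t^kx}$ has degree $k$ and $F_{t^kA}$ has degree $k-1$, for $x\in\g$ and $A\in\fa$.

\section{Sections of the tangent and normal sheaves}\label{sec:sections}

In this section, we compute the sections of the three sheaves in \eqref{eq:normal}. We first find the sections whose highest-root component vanishes. We then use \eqref{eq:comm} to decide which components occur.

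\subsection{Sections with vanishing highest-root component}

Put $\fk=t^\lambda\cdot\g(O)$, where $t^\lambda$ acts by the adjoint action. Thus
\[
\fk=\fh(O)\oplus\bigoplus_{\alpha\in\Phi}t^{\la\lambda,\alpha\ra}O\,x_\alpha .
\]
The stabilizer of $e_\lambda$ in $G(O)$ is the connected group $H=G(O)\cap t^\lambda G(O)t^{-\lambda}$. It contains $B^-(O)$ and $t^\lambda N^+t^{-\lambda}$. We treat $\cT$ and $\cN$ together, by setting
\[
(\fl,c)=(\fk,m)\ \text{ for }\cT,\qquad (\fl,c)=(\fk+\g(O),0)\ \text{ for }\cN .
\]
In both cases, the space of sections over $\Gr_\lambda$ is
\[
\cS(\fl)=\{s\colon G(O)\to\g(K)/\fl\text{ regular}\mid s(gh)=h^{-1}s(g)\text{ for }h\in H\}.
\]
Composition with $\pi$ gives a $G(O)\rtimes\Gm$-equivariant map $\pi\colon\cS(\fl)\to\mathcal W_c$. In this description,
\begin{equation}\label{eq:xi}
\xi_x(g)=g^{-1}x,\qquad \xi_A(g)=g^{-1}(A\circ\dlog g)+(g^{-1}A)\circ\lambda t^{-1}.
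\end{equation}
By \eqref{eq:low}, we have $\pi\xi_x=F_x$ and $\pi\xi_A=F_A$.

Let $\fd\subset\fh(K)/\fh(O)$ be the span of the elements $\omega_i^\vee t^{-j}$ with $1\leq j\leq\lambda_i$.

\begin{proposition}\label{prop:kernel}
The map $\pi$ is injective on $\cS(\fk)$. Its kernel on $\cS(\fk+\g(O))$ consists of the constant maps with value in $\fd$.
\end{proposition}

\begin{proof}
Let $0\neq s\in\cS(\fk)$. The values of $s$ span a nonzero $H$-module, which contains a nonzero vector fixed by the unipotent group $t^\lambda N^+t^{-\lambda}$. Applying $t^{-\lambda}$ identifies $\g(K)/\fk$ with $\g\otimes(K/O)$, and identifies the fixed vectors with $x_\theta\otimes(K/O)$. Hence $\pi s\neq0$.

Now let $\fl=\fk+\g(O)$, and let $\cS_0$ be the kernel of $\pi$. A finite-dimensional submodule of $\cS_0$ consists of maps into a finite-dimensional $B^-(O)$-module in which the weight $\theta$ does not occur. Filter that module with one-dimensional quotients. By Lemma~\ref{lem:weyl}, the only possible $G$-constituents of $\cS_0$ are $\C$ and $V(\theta_s)$.

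The action maps $t^j\g\otimes\cS_0\to\cS_0$ are $G$-equivariant. They kill $\cS_0^G$, because $\g$ does not occur in $\cS_0$. They preserve the $V(\theta_s)$-isotypic part, because $\g\otimes V(\theta_s)$ has no invariants.

Suppose that this isotypic part is nonzero. Then it contains a copy $E$ of $V(\theta_s)$ killed by $t\g(O)$. Evaluation at $1$ is a nonzero $H$-equivariant map $E\to\g(K)/\fl$. A highest weight vector $v$ generates $E$ under $B^-$, so its image is nonzero. This image has weight $\theta_s$ and is killed by $t\fh$, so it is a multiple of $x_{\theta_s}t^{-1}$.

Choose a simple root $\alpha_i$ such that $\theta_s+\alpha_i$ is a root, and put $d=\la\alpha_i^\vee,\theta_s\ra$. Then $x_{-\alpha_i}^{d+1}v=0$. On the other hand, $(\operatorname{ad}x_{-\alpha_i})^{d+1}x_{\theta_s}$ is a nonzero multiple of $x_\beta$, where $\beta=s_i(\theta_s+\alpha_i)$ is a positive root. Since $x_\beta t^{-1}\notin\fl$, this is a contradiction.

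Therefore $G(O)$ acts trivially on $\cS_0$, and $\cS_0$ consists of constant maps with $H$-invariant value. A $T$-invariant element of $\g(K)/\fl$ is the class of some $h\in\fh(K)$. It is killed by $\operatorname{Lie}H$ if and only if $\alpha(h)\in t^{-\la\lambda,\alpha\ra}O$ for all positive roots $\alpha$. It suffices to impose this for the simple roots, and the resulting space is $\fd$.
\end{proof}

\subsection{The Sugawara test}

The next lemma is modeled on \cite[Proposition~2.5]{BHY2}. There, a Segal-Sugawara operator is used to test a current. Here the roles are exchanged.

\begin{lemma}\label{lem:test}
Let $A_0=1$ and $\gamma=0$, or, in type $C$, let $A_0\in\fs$ be a highest weight vector and $\gamma=\theta_s$. Suppose that $k<c$ and $F_{t^kA_0}\in\pi\cS(\fl)$. Then $\fl=\fk$ and $k\geq\la\lambda,\gamma\ra$.
\end{lemma}

\begin{proof}
There is an element $h\in\fh$ with $\gamma(h)=0$ and $A_0\circ h\neq0$. For $\gamma=0$, any nonzero $h$ will do. For $\gamma=\theta_s$, take $h=\alpha_1^\vee$. It commutes with $A_0$ and is invertible on the image of $A_0$, so $A_0\circ h=hA_0\neq0$.

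Write $F_{t^kA_0}=\pi s$. By complete reducibility, we may assume that $s$ has weight $\gamma$, and that $s$ is $G$-invariant if $\gamma=0$. For $x\in\g$ with $x\cdot A_0=0$, put
\[
r_x=(xt)\cdot s+\xi_{t^kA_0\circ x}.
\]
By \eqref{eq:comm}, $\pi r_x=0$. If $\gamma=\theta_s$, then $r_h$ has weight $\theta_s$. If $\gamma=0$, then $x\mapsto r_x$ is a $G$-equivariant map on $\g$. By Proposition~\ref{prop:kernel}, $G$ acts trivially on $\ker\pi$. So $r_h=0$ in both cases.

Now evaluate at $1$. The vector $s(1)$ has weight $\gamma$, so
\[
\bigl((ht)\cdot s\bigr)(1)=[ht,s(1)]=\gamma(h)\,t\,s(1)=0 .
\]
It follows that $t^kA_0\circ h\in\fl$. Here $A_0\circ h$ is a nonzero vector of weight $\gamma$, and $\la\lambda,\gamma\ra\geq0$. If $\fl=\fk$, we get $k\geq\la\lambda,\gamma\ra$. If $\fl=\fk+\g(O)$, we get $k\geq0=c$, contrary to the hypothesis.
\end{proof}

\subsection{Main theorem on sections}

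\begin{theorem}\label{thm:sections}
The sections $\xi_x$, $\xi_A$ and the constant sections give isomorphisms
\begin{align}
H^0(\Gr_\lambda,\cT)&\simeq\g(K)/t^m\g(O)\ \oplus\ \fa_\lambda/t^m\fa(O),\label{eq:HT}\\
H^0(\Gr_\lambda,\cN)&\simeq\g(K)/\g(O)\ \oplus\ \fd,\label{eq:HN}\\
H^0(X,T_X)&\simeq\g(O_m)\ \oplus\ tO/t^mO\ \oplus\ t^{m_s}\fs(O)/t^m\fs(O).\label{eq:HX}
\end{align}
The cokernel of $H^0(\Gr_\lambda,\cT)\to H^0(\Gr_\lambda,\cN)$ is $\fd/\C\lambda t^{-1}$.
\end{theorem}

\begin{proof}
The image of $\pi$ contains every $F_x$. By Proposition~\ref{prop:W}, it is therefore determined by the subspace of those $A\in\fa(K)/t^c\fa(O)$ for which $F_A\in\pi\cS(\fl)$. This subspace is stable under $G\times\Gm$, so it is a sum of pieces $\C t^k$ and $t^k\fs$. By Lemmas~\ref{lem:fields} and~\ref{lem:test}, it equals $\fa_\lambda/t^m\fa(O)$ for $\cT$, and it is zero for $\cN$. Together with Proposition~\ref{prop:kernel}, this proves \eqref{eq:HT} and \eqref{eq:HN}.

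Let $A\in\fa_\lambda$. Since $m_s\geq1$, its constant term $A(0)$ is a scalar. By \eqref{eq:xi}, the image of $\xi_A$ in $H^0(\Gr_\lambda,\cN)$ is the constant section $A(0)\lambda t^{-1}$. This determines the kernel and the cokernel of the map from \eqref{eq:HT} to \eqref{eq:HN}. The kernel is $H^0(\Gr_\lambda,T_{\Gr_\lambda})$. It equals $H^0(X,T_X)$, because $X$ is normal and $\Gr_\lambda$ is its smooth locus.
\end{proof}

\begin{remark}
By \eqref{eq:HT}, for $k\geq-1$ the vector field of $L_k$ vanishes on $X$ if and only if $k\geq m-1$. This is the geometric form of \cite[Theorem~2.4]{BHY2}. It holds in every type, and the bound is sharp.
\end{remark}

\section{Automorphism groups and the classification}\label{sec:aut}

In this section, we pass from vector fields to isomorphisms. We prove Theorems~\ref{intro:aut} and~\ref{intro:iso}, and then treat the affine Grassmannian itself.

\subsection{The isomorphism problem}

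Every automorphism of $X$ preserves the ample generator of $\operatorname{Pic}X$. So $\Aut(X)$ is a linear algebraic group, and its Lie algebra is given by \eqref{eq:HX}.

Loop rotation grades this Lie algebra by nonnegative integers. The part of positive degree is a nilpotent ideal. The part of degree zero is $\g$ if $m=1$, and $\g\oplus\C\xi_t$ if $m\geq2$, with one exception. The exception occurs in type $C_n$ when $m_s=1<m$, that is, when $\lambda=\omega_1^\vee=\theta^\vee$. We call this case \emph{special}.

In the special case, $X$ is the cone over the second Veronese embedding of $\mathbb P^{2n-1}$, which is the weighted projective space $\mathbb P(1^{2n},2)$. Its automorphism group is connected, and has maximal semisimple subgroups of type $A_{2n-1}$. In every other case, $G$ is a maximal connected semisimple subgroup of $\Aut(X)$.

\begin{lemma}\label{lem:equiv}
Let $\phi\colon X\to X'$ be an isomorphism between non-special spherical Schubert varieties, attached to $(G,\lambda)$ and $(G',\lambda')$. Fix pinnings of $G$ and $G'$. After composition with an element of $\Aut^0(X')$, the map $\phi$ is equivariant for a pinned isomorphism $\sigma\colon G\to G'$. Moreover, $\sigma(\lambda)=\lambda'$ and $\phi(e_\lambda)=e_{\lambda'}$.
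\end{lemma}

\begin{proof}
Maximal connected semisimple subgroups of $\Aut^0(X')$ are conjugate, so we may assume that $\phi G\phi^{-1}=G'$. Composing with an element of $G'$ makes the resulting isomorphism $\sigma$ pinned.

The map $\phi$ preserves smooth loci and torus-fixed points. Hence $\phi(e_\lambda)=e_\nu$ for some $\nu$ in the Weyl group orbit of $\lambda'$. A root $\alpha$ of $G'$ occurs in $T_{e_\nu}\Gr_{\lambda'}$ with multiplicity $\max(\la\nu,\alpha\ra,0)$, and these numbers determine $\nu$. Comparing with $T_{e_\lambda}\Gr_\lambda$ gives $\nu=\sigma(\lambda)$. This coweight is dominant, so it equals $\lambda'$.
\end{proof}

\begin{theorem}\label{thm:iso}
The spherical Schubert varieties attached to $(G,\lambda)$ and $(G',\lambda')$ are isomorphic if and only if some isomorphism of Dynkin diagrams carries $\lambda$ to $\lambda'$.
\end{theorem}

\begin{proof}
The condition is clearly sufficient. By Lemma~\ref{lem:equiv}, it is necessary when neither variety is special.

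Suppose that $X=\mathbb P(1^{2n},2)$ and $X'\simeq X$. If $X'$ is special, then comparing dimensions shows that $G'$ has type $C_n$. If $X'$ is not special, then $G'$ has type $A_{2n-1}$. Since $X'$ is singular, $\lambda'$ is then a sum of at least two fundamental coweights. This gives $\dim X'\geq2(2n-1)>2n=\dim X$, a contradiction.
\end{proof}

\subsection{Automorphism groups}

The group $G(O)\rtimes\Aut(O)$ acts on $X$. The kernel of its projection to $G(O_m)\rtimes\Aut(O_m)$ is connected, and the Lie algebra of this kernel acts trivially by \eqref{eq:HT}. So we obtain a homomorphism
\begin{equation}\label{eq:hom}
G(O_m)\rtimes\bigl(\Aut(O_m)\times\Out_\lambda\bigr)\longrightarrow\Aut(X).
\end{equation}

\begin{theorem}\label{thm:aut}
The homomorphism \eqref{eq:hom} is injective, and it is an isomorphism if $G$ is not of type $C$. In type $C$, the group $\Aut(X)$ is connected, and its Lie algebra is the sum of the Lie algebra of the source of \eqref{eq:hom} and $\lambda_1$ copies of $\fs$.
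\end{theorem}

\begin{proof}
The source of \eqref{eq:hom} acts faithfully on $\g(O_m)\subset H^0(X,T_X)$, which gives injectivity. The assertions about Lie algebras follow from \eqref{eq:HX}, since $m-m_s=\lambda_1$ in type $C$. The group $\Aut(O_m)$ is connected, and $\Out_\lambda$ is trivial in type $C$. So it remains to show that $\Aut(X)=\Aut^0(X)\cdot\Out_\lambda$. We may assume that $X$ is not special.

Let $\phi\in\Aut(X)$. By Lemma~\ref{lem:equiv}, we may modify $\phi$ by elements of $\Aut^0(X)$ and $\Out_\lambda$ so that it commutes with $G$ and fixes $e_\lambda$. Then $\phi$ preserves the $\g$-isotypic part $\g\otimes O_m$ of $H^0(X,T_X)$. It acts there by $1\otimes\psi$, for some linear automorphism $\psi$ of $O_m$. Since $\phi$ preserves the bracket, $\psi$ is an algebra automorphism.

The group $\Aut(O_m)$ fixes $e_\lambda$, so after a further modification we may assume that $\psi=1$. Now $\phi$ commutes with the connected group $G(O_m)$ and fixes $e_\lambda$. It is the identity on the dense orbit $\Gr_\lambda$, and hence on $X$.
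\end{proof}

Let $\Gr_G^0$ be the neutral component of $\Gr_G$, and let $\Out$ be the group of diagram automorphisms. The loop group of the simply-connected cover acts transitively on $\Gr_G^0$, so the following result describes all automorphisms of this ind-variety.

\begin{corollary}\label{cor:Gr}
In every type, the automorphisms of $\Gr_G^0$ which fix $e$ form the group $G(O)\rtimes(\Aut(O)\times\Out)$.
\end{corollary}

\begin{proof}
Embed $\Gr_G^0$ by the ample generator of its Picard group. Every automorphism then sends lines to lines. The union of the lines through $e$ is $G(O)$-stable, and it contains the cone $\Gr_{\preceq\theta^\vee}$. If it contains $e_\nu$ with $\nu\neq0$, then the line joining $e$ and $e_\nu$ lies in $\Gr_G^0$ and is stable under $T\times\Gm$. The stable curves through $e$ join $e$ to the points $e_{j\alpha^\vee}$ with $j\geq1$, and have degree $j|\theta|^2/|\alpha|^2$. So $\nu$ is conjugate to $\theta^\vee$, and the union of the lines through $e$ is $\Gr_{\preceq\theta^\vee}$.

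By convolution, the points joined to $e$ by a chain of at most $r$ lines form the variety $X_r=\Gr_{\preceq r\theta^\vee}$. Hence an automorphism $\phi$ which fixes $e$ preserves every $X_r$.

We claim that $\phi|_{X_r}$ lies in $G(O_{2r})\rtimes(\Aut(O_{2r})\times\Out)$. Outside type $C$, this is Theorem~\ref{thm:aut}. In type $C$, the group $\Aut(X_{2r})$ is connected, and its additional vector fields are the $\xi_A$ with $A\in t^{2r}\fs(O)$. These vanish on $X_r$ by \eqref{eq:HT}, which proves the claim. The $X_r$ exhaust $\Gr_G^0$, and the corollary follows by passing to the inverse limit.
\end{proof}

\section{Deformations}\label{sec:def}

In this section, we prove that $H^1(X,\cT)=0$, so that every first-order deformation of $X$ maps to $\Gr_G$. We then compare the Beilinson-Drinfeld family with Theorem~\ref{thm:sections}.

\subsection{A vanishing theorem}

Let $I$ be the standard Iwahori subgroup, extended by loop rotation, and let $P_i\supset I$ be the minimal parahoric subgroups. Let $\delta$ be the character of loop rotation. We call a finite-dimensional $I$-module \emph{small} if its weights lie in
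\[
\Sigma=(\Phi\cup\{0\})+\Z\delta .
\]
An $I$-module $M$ defines a vector bundle on each Bott-Samelson variety
\[
Z=P_{i_1}\times^I\cdots\times^IP_{i_r}/I ,
\]
and we write $H^q(Z,M)$ for its cohomology. For vanishing results of the following kind in finite type, see \cite{Ka,CKP}.

\begin{lemma}\label{lem:BS}
If $M$ is small, then $H^q(Z,M)=0$ for $q\geq2$.
\end{lemma}

\begin{proof}
The complex $R\Gamma(Z,M)$ is obtained from $M$ by applying the derived induction functors $R\Gamma(P_i/I,-)$ in succession. Let $\beta\in\Sigma$. The weights of $H^0(P_i/I,\C_\beta)$ and $H^1(P_i/I,\C_\beta)$ lie in $\beta+\Z\alpha_i$, between $\beta$ and $s_i\beta$. They belong to $\Sigma$, because root strings are unbroken. Their finite parts are no longer than that of $\beta$. For $H^1$ they lie strictly between $\beta$ and $s_i\beta$, so their finite parts are strictly shorter.

At most three lengths occur in $\Phi\cup\{0\}$. It follows that every $H^q(Z,M)$ is small, that $H^q(Z,M)=0$ for $q\geq3$, and that all weights of $H^2(Z,M)$ lie in $\Z\delta$.

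Next we claim that the group cohomology $H^p(I,M')$ vanishes for $p\geq2$ and every small $M'$. It suffices to treat $M'=\C_\beta$. By the theorem of Garland and Lepowsky \cite{GL}, $H^p(I,\C_\beta)\neq0$ only if $\beta=\hat\rho-w\hat\rho$ for an affine Weyl group element $w$ of length $p$. Here $\hat\rho$ is the affine Weyl vector. In that case $(\beta\mid\beta)=2(\hat\rho\mid\beta)$. For $\beta\in\Z\delta$ this forces $\beta=0$. For a real root $\beta$ it says that $\la\beta^\vee,\hat\rho\ra=1$, so $\beta$ is simple. Hence $p\leq1$, proving the claim.

By Frobenius reciprocity, and since $H^*(P_i,-)=H^*(I,-)$ on $P_i$-modules \cite[I.4.5, II.4.7]{Ja}, the functors $R\Gamma(P_i/I,-)$ do not change $I$-cohomology. So there is a spectral sequence
\[
H^p\bigl(I,H^q(Z,M)\bigr)\Longrightarrow H^{p+q}(I,M).
\]
By the claim, it is concentrated in the columns $p=0,1$, and $H^2(I,M)=0$. Therefore $H^2(Z,M)^I=0$. The same holds after twisting $M$ by any multiple of $\delta$. Thus $H^2(Z,M)$ has no $I$-eigenvector, and it vanishes by the Lie-Kolchin theorem.
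\end{proof}

\begin{proposition}\label{prop:H1}
We have $H^1(X,\cT)=0$.
\end{proposition}

\begin{proof}
Let $\mathcal G$ be the family of lattices $g\,\g(O)\subset\g(K)$, for $ge\in X$. We have
\[
t^m\g(O)\subset\mathcal G\subset t^{-m}\g(O),
\]
since this holds on the dense orbit. For $N\geq m$, put $\mathcal K_N=\mathcal G/t^N\g(O)$. There is an exact sequence
\[
0\to\mathcal K_N\to\cO_X\otimes\bigl(\g(K)/t^N\g(O)\bigr)\to\cT\to0 .
\]
Since $\cO_X$ has no higher cohomology, $H^1(X,\cT)\simeq H^2(X,\mathcal K_N)$, compatibly with changing $N$. So the projection $\mathcal K_{3m}\to\mathcal K_m$ induces an isomorphism on $H^2$. This projection factors through $\mathcal G/t^{2m}\mathcal G$, which is the homogeneous bundle attached to the small module $\g(O_{2m})$.

The pullback of this bundle to a Bott-Samelson resolution of $X$ is attached to a small module too. Indeed, it is attached to the twist of $\g(O_{2m})$ by a length zero element of the extended affine Weyl group, and such elements preserve $\Sigma$. By Lemma~\ref{lem:BS} and Section~\ref{subsec:not}(1), we get $H^2(X,\mathcal G/t^{2m}\mathcal G)=0$. The proposition follows.
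\end{proof}

\subsection{The Beilinson-Drinfeld family}

Let $\mathcal Gr\to\A^\lambda$ be the Beilinson-Drinfeld Grassmannian. Over $p$, it parametrizes $G$-bundles on $\A^1$ trivialized away from the zeros of $\prod_ip_i$. It is ind-projective, carries an action of $G(\C[t])$, and has the section
\[
e_p=\prod_i\omega_i^\vee(p_i).
\]
The $G(\C[t])$-orbit of $e_p$ is dense in the variety $\cX_p$ of \eqref{eq:fiber}. The following lemma is known; compare \cite{Zh1,DFF}. We include a proof, because we need it over the space of unordered roots.

\begin{lemma}\label{lem:BD}
There is a closed subscheme $\cX\subset\mathcal Gr$, flat and projective over $\A^\lambda$, whose fibers are the reduced varieties $\cX_p$.
\end{lemma}

\begin{proof}
Let $\mathscr L$ be the determinant line bundle of the adjoint representation. It is relatively ample, and it factorizes over the zeros of $\prod_ip_i$. For dominant coweights $\mu,\nu$, we have
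\[
\dim H^0(\Gr_{\preceq\mu+\nu},\mathscr L^k)=\dim H^0(\Gr_{\preceq\mu},\mathscr L^k)\cdot\dim H^0(\Gr_{\preceq\nu},\mathscr L^k)
\]
for $k\geq1$, by \cite{FL,Zh1}. So the Hilbert polynomial of $\cX_p$ does not depend on $p$.

Over the open set where $\prod_ip_i$ has simple roots, the $\cX_p$ form an \'etale locally trivial family. Let $S$ be the reduced closure of the corresponding section of the relative Hilbert scheme. Then $S\to\A^\lambda$ is proper and birational. A point of $S$ above $p$ is a subscheme which contains $ge_p$ for every $g\in G(\C[t])$, since this is a closed condition. It therefore contains $\cX_p$, and it equals $\cX_p$ by comparison of Hilbert polynomials. Thus $S\to\A^\lambda$ is bijective, and it is an isomorphism by Zariski's main theorem.
\end{proof}

\subsection{Main theorem on deformations}

Let $T^1_X$ be the space of first-order deformations of $X$.

\begin{theorem}\label{thm:def}
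There is a natural isomorphism $T^1_X\simeq\fd/\C\lambda t^{-1}$. The restriction of $\cX$ to $\A^\lambda_0$ is a semiuniversal deformation of $X$ at $o$.
\end{theorem}

\begin{proof}
Let $X_\epsilon$ be a first-order deformation, and let $j\colon\Gr_\lambda\to X$ be the inclusion. Since $j_*\cO_{\Gr_\lambda}=\cO_X$, we have $\cO_{X_\epsilon}=j_*j^*\cO_{X_\epsilon}$. So restriction gives an injection
\[
T^1_X\hookrightarrow H^1(\Gr_\lambda,T_{\Gr_\lambda}).
\]
By formal smoothness, the inclusion $X\to\Gr_G$ extends locally to $X_\epsilon$. The local extensions form a torsor under $\cT$. By Proposition~\ref{prop:H1}, there is a global extension. Hence the class of $X_\epsilon$ maps to zero in $H^1(\Gr_\lambda,\cT)$. The long exact sequence of \eqref{eq:normal} and Theorem~\ref{thm:sections} now give
\begin{equation}\label{eq:T1}
T^1_X\hookrightarrow H^0(\Gr_\lambda,\cN)\big/\operatorname{im}H^0(\Gr_\lambda,\cT)=\fd/\C\lambda t^{-1}.
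\end{equation}

A tangent vector to $\A^\lambda$ at $o$ has the form $p_i=t^{\lambda_i}+\epsilon q_i$, with $\deg q_i<\lambda_i$. Over $\C[\epsilon]/\epsilon^2$, the polynomial $\prod_ip_i$ defines the same formal disc and punctured disc as $t$. So $\mathcal Gr$ restricts to the constant family with fiber $\Gr_G$. The family $\cX$ restricts to an embedded deformation of $X$, and defines a section $s_q$ of $\cN$. We have
\[
e_p=(1+\epsilon h_q)\,e_\lambda,\qquad h_q=\sum_iq_i\,t^{-\lambda_i}\,\omega_i^\vee\in\fd .
\]
The embedded deformation contains $ge_p$ for every $g\in G(\C[t])$. Hence $s_q$ is the constant section $h_q$.

The map $q\mapsto h_q$ is an isomorphism $T_o\A^\lambda\simeq\fd$, so \eqref{eq:T1} is surjective. The element $\lambda t^{-1}$ corresponds to $q_i=\lambda_it^{\lambda_i-1}$. This is the direction in which all roots are translated together, and it is transversal to $\A_0^\lambda$. Thus the Kodaira-Spencer map $T_o\A^\lambda_0\to T^1_X$ is bijective. A deformation over a smooth base with bijective Kodaira-Spencer map is semiuniversal \cite{Se}.
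\end{proof}

\begin{corollary}\label{cor:smooth}
In a flat projective family over a variety, every fiber near a fiber isomorphic to $X$ is a product $\Gr_{\preceq\nu_1}\times\dots\times\Gr_{\preceq\nu_r}$, where the $\nu_j$ are dominant coweights with sum $\lambda$. The variety $X$ is infinitesimally rigid if and only if $\lambda$ is fundamental. It is smoothable if and only if $\lambda$ is a sum of minuscule coweights.
\end{corollary}

\begin{proof}
By Theorem~\ref{thm:def} and Grothendieck's existence theorem, such a family is a pullback of $\cX$ over the completed local ring of its base. By Artin approximation \cite{Ar}, applied to the scheme of isomorphisms between the two families, it is a pullback of $\cX$ over an \'etale neighborhood. The first assertion now follows from \eqref{eq:fiber}.

The second assertion holds because $\dim T^1_X=\sum_i\lambda_i-1$. For the third, a nonzero $\nu$ gives a smooth variety $\Gr_{\preceq\nu}$ exactly when $\nu$ is minuscule, by Section~\ref{subsec:not}(2). This proves necessity. Conversely, if $\lambda$ is a sum of minuscule coweights, then the general fiber of $\cX$ is smooth.
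\end{proof}

In particular, no spherical Schubert variety of type $E_8$, $F_4$ or $G_2$ is smoothable.

\appendix
\section{The small Weyl modules}\label{app}

In this appendix, we prove Lemma~\ref{lem:weyl}. Let $E\subset\cF_\eta$ be a nonzero finite-dimensional $G(O)\rtimes\Gm$-submodule. Its dual is generated by evaluation at $1$. This functional has weight $-\eta$, and it is killed by $(\operatorname{Lie}N^-)(O)$ and by $t\fh(O)$. Twisting $E^*$ by the Chevalley involution gives a finite-dimensional graded $\g[t]$-module $W=\bigoplus_{d\geq0}W_d$, generated by a vector $w$ of weight $\eta$ with
\[
(\operatorname{Lie}N^+)[t]\,w=0,\qquad t\fh[t]\,w=0 .
\]
So $\eta$ is dominant, which means that $\eta\in\{\theta,\theta_s,0\}$.

We have $W_0=V(\eta)$. Since $t\g$ generates $t\g[t]$, the module $W_{d+1}$ is a quotient of $\g\otimes W_d$. The $\eta$-weight space of $W$ is $\C w$. Hence, for $d\geq1$, every constituent of $W_d$ is of the form $V(\nu)$ with $\nu\in\{\theta_s,0\}$ and $\nu\prec\eta$.

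\subsection{The weights $0$ and $\theta_s$}
If $\eta=0$, then $W_1=0$. If $\eta=\theta_s$, then $W_1$ is a trivial $\g$-module. As $\g\otimes V(\theta_s)$ has no invariants, we again get $W_1=0$. In both cases $E\simeq V(\eta)$.

\subsection{The weight $\theta$ outside type $C$}
The module $V(\theta_s)$ does not occur in $\g\otimes\g$. In type $B_n$ with $n\geq3$, the constituents of $\g\otimes\g$ are $\C$, $\g$, the fourth exterior power of the vector representation, and the modules with highest weights $(2)$, $(2,2)$ and $(2,1,1)$. In type $F_4$, they have dimensions $1,52,324,1053,1274$. In type $G_2$, they have dimensions $1,14,27,77,77$. None of them is $V(\theta_s)$.

Hence, in all types other than $C$, the module $W_1$ is a quotient of $(\g\otimes\g)^G=\C$. Then $W_2$ is a quotient of $\g$, so $W_2=0$. Thus $\dim E\leq\dim\g+1$.

\subsection{The weight $\theta$ in type $C$}
Here $\theta_s=\theta-\alpha_1$, so the $\theta_s$-weight space of $W_d$ is spanned by $(x_{-\alpha_1}t^d)w$. Since $\la\alpha_1^\vee,\theta\ra=2$, this vector vanishes for $d\geq2$, by the $\mathfrak{sl}_2$ case of \cite{CP}. Therefore $W_1$ is a quotient of $\C\oplus\fs$, and $W_2$ is a trivial $\g$-module. As $\g\otimes W_1$ has no invariants, $W_2=0$. Thus $\dim E\leq\dim\g+\dim\fa$.

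The space $\cF_\eta$ is the directed union of the modules $E$, so Lemma~\ref{lem:weyl} follows. \qed

\section*{Disclosure of AI use}
This paper was written by an AI system. No step relies on a computer calculation.

\end{document}
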